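# Every sublogarithmic round complexity on trees is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a locally checkable specification, can one decide how many communication rounds are needed to meet it on all trees of bounded degree? The answer is known to be yes from $\log n$ rounds upwards. We show that it is no everywhere below $\log n$. It is undecidable whether a specification can be met in $O(1)$ rounds or needs $\Omega(\log n)$ rounds, even with randomized or quantum algorithms. For deterministic algorithms the same holds on regular trees without inputs. It follows that round-elimination fixed points cannot prove all $\Omega(\log n)$ lower bounds, even for problems without inputs.

## 1. Introduction

Aiswarya, Bollig and Gastin [1] showed that, once the number of rounds is bounded, automata can verify a distributed algorithm with identifiers on rings of every size. They chose this parameter because good algorithms use few rounds. They also proposed extending the approach to other architectures with a decidable logic, of which trees are the basic example.

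Their method takes the round bound as given. We ask whether the bound can itself be determined automatically: *given only a specification, can one decide whether a fast algorithm exists?* The standard form of this question goes back to Naor and Stockmeyer [2]. It concerns locally checkable labeling problems (LCLs) in the LOCAL model, where a message travels one edge per round.

### Previous results

The complexity of an LCL is decidable on paths and cycles, by automata-theoretic methods [2, 3, 4], and on rooted regular trees without inputs [5]. It is undecidable on grids [2].

On bounded-degree trees, the possible deterministic complexities are $O(1)$, $\Theta(\log^* n)$, $\Theta(\log n)$ and $\Theta(n^{1/k})$. Randomization adds $\Theta(\log\log n)$; see [6]. The following was known about deciding among them.

- Chang and Pettie [7] showed that $O(\log n)$ solvability is decidable. Chang [8] showed that the exponent $k$ is computable.
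- Reznik [9] recently showed that distinguishing $O(1)$ from $\Theta(\log^* n)$ is undecidable. All problems in that reduction are solvable in $O(\log^* n)$ rounds, because symmetry breaking switches off their checks. The reduction also encodes inputs in the shape of the tree, so it does not cover regular trees.

This left open the decidability of $O(\log^* n)$ solvability and of randomized $O(\log\log n)$ solvability [6, §1.4]. On regular trees without inputs, both $O(1)$ and $O(\log^* n)$ solvability were open [10, §2].

A related question of Brandt and Olivetti [11, Open Problem 8.3] asks whether every $\Omega(\log n)$ lower bound can be proved by relaxing the problem to a nontrivial fixed point of round elimination. This is false for problems with inputs [12]. It was open for problems without inputs.

### New results

**Theorem 1.** From a Turing machine $M$ one can compute an LCL without inputs on trees of maximum degree 3 with the following properties.

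- If $M$ halts, the LCL has a deterministic $O(1)$-round algorithm.
- If $M$ does not halt, every deterministic, randomized or quantum algorithm for it needs $\Omega(\log n)$ rounds.

**Theorem 2.** There is a constant $\Delta_0$ such that, for every fixed $\Delta\ge\Delta_0$, one can compute from $M$ a node-edge problem without inputs on $\Delta$-regular trees with the following properties.

- If $M$ halts, the problem has a deterministic $O(1)$-round algorithm.
- If $M$ does not halt, every deterministic algorithm for it needs $\Omega(\log n)$ rounds.

**Corollary 3.** Parts (a)–(c) concern LCLs without inputs on trees of maximum degree 3.

- **(a)** For every function $f$ with $1\le f(n)=o(\log n)$, solvability in $O(f(n))$ rounds is undecidable. This holds for deterministic, randomized and quantum algorithms.
- **(b)** It is undecidable to distinguish $\Theta(\log^* n)$ from $\Omega(\log n)$. The same holds for randomized $\Theta(\log\log n)$ and randomized $\Omega(\log n)$.
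- **(c)** No computable function of the specification bounds the number of rounds needed by those LCLs that are solvable in $O(1)$ rounds.
- **(d)** For every $\Delta\ge\Delta_0$, some solvable problem without inputs on $\Delta$-regular trees needs $\Omega(\log n)$ deterministic rounds but has no relaxation to a nontrivial round-elimination fixed point.

Together with [7, 8], part (a) determines the decidability of every boundary between complexity classes on bounded-degree trees. Part (c) and the classical cases of (a) with $f=1$ also follow from [9].

### The idea

Nodes may be marked left, right, bottom or top. A node that does not see two opposite marks nearby can use its distances to the marks as coordinates in a large square. Adjacent nodes obtain adjacent points. A contraction of a loop in a simplicial complex therefore gives a constant-time labeling rule. A node that does see opposite marks is excused, provided it supplies paths to them.

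Conversely, replace each point of a large square by a cloud of vertices, and join adjacent clouds by expanders of large girth. A fast algorithm cannot tell this graph from a tree, and it cannot produce excuses on it. Taking majorities in the clouds recovers a contraction of the loop. Identifiers and randomness do not affect this argument.

Several ingredients are borrowed. Loop contractibility was used for wait-free computability by Gafni and Koutsoupias [13] and by Herlihy and Rajsbaum [14]. Sparse random blow-ups go back to Erdős and to Nešetřil and Rödl [15]. Running a tree algorithm on a graph of large girth is Linial's argument [16]. Theorem 2 also uses Marks's determinacy method [17], in the form with identifier graphs from [18]. We use these games to force an algorithm to generate its own hard input.

## 2. Conventions

An *LCL* has finite input and output alphabets, a degree bound, and a finite list of allowed labeled neighborhoods of some fixed radius.

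In the LOCAL model, nodes know the number $n$ of nodes. They have port numbers and distinct identifiers from a polynomial range. They communicate with their neighbors in synchronous rounds. Randomized and quantum algorithms must be correct with probability at least $1-1/n$.

We use only two standard properties of a $t$-round algorithm. First, it can be run with parameter $n$ on a graph that is not an $n$-node tree. Second, the joint distribution of its outputs on a set of nodes depends only on the radius-$t$ neighborhood of that set.

A *$\Delta$-regular tree* is a finite tree with all degrees in $\{1,\Delta\}$. A *node-edge problem* asks for a labeling of the half-edges from a finite alphabet. It specifies the allowed multisets of labels on an edge and around a node of degree $\Delta$. This is the usual setting of round elimination.

## 3. From loops to local problems

### 3.1 Loops and squares

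We use the Novikov–Boone theorem in the following form [19, Chapter 12]: there is a finitely presented group such that the halting problem many-one reduces to its word problem.

Triangulate its presentation complex and take the barycentric subdivision. This gives a finite two-dimensional simplicial complex $K$ in which any three pairwise adjacent vertices span a triangle. We fix $K$ throughout. Let $H$ be its vertex set, and write $h\sim h'$ if $h$ and $h'$ are equal or adjacent.

A *loop* is a sequence $\gamma=(\gamma_0,\dots,\gamma_m)$ in $H$ with $m\ge1$, $\gamma_m=\gamma_0$ and $\gamma_i\sim\gamma_{i+1}$. From $M$ one can compute a loop that is contractible in $K$ if and only if $M$ halts. It therefore suffices to construct our problems from a loop $\gamma$.

A *label* is a pair $(h,p)\in H\times\{0,\dots,m\}$. Labels $(h,p)$ and $(h',p')$ are *compatible* if $h\sim h'$ and $|p-p'|\le1$.

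There are four *marks*, forming two *opposite* pairs $\{\mathsf L,\mathsf R\}$ and $\{\mathsf B,\mathsf T\}$. A label $(h,p)$ *obeys* a mark under the following conditions.

| Mark | Condition |
|---|---|
| $\mathsf L$ | $h=\gamma_0$ and $p=0$ |
| $\mathsf R$ | $h=\gamma_0$ and $p=m$ |
| $\mathsf B$ | $h=\gamma_p$ |
| $\mathsf T$ | $h=\gamma_0$ |

In a *marked graph*, each vertex carries a possibly empty set of marks. A labeling is *proper* if every label obeys the marks of its vertex and adjacent vertices have compatible labels.

The *square* $S_N$ has vertex set $\{-N,\dots,N\}^2$. Two points are adjacent if their $\ell_\infty$-distance is 1. The points on the left, right, bottom and top sides carry $\mathsf L,\mathsf R,\mathsf B,\mathsf T$, respectively.

**Lemma 4.** The loop $\gamma$ is contractible if and only if $S_N$ has a proper labeling for some $N\ge1$.

*Proof.* Regard $\gamma$ as a piecewise linear map $[0,m]\to K$.

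Let $(h,p)$ be a proper labeling. Cut each unit cell along a diagonal. The corners of each resulting triangle are pairwise adjacent, so $h$ extends to a simplicial map from the solid square to $K$. This map is constantly $\gamma_0$ on three sides. On the bottom side it is $\gamma$ composed with a path from $0$ to $m$ in $[0,m]$, which is homotopic to $\gamma$ with fixed endpoints. Hence $\gamma$ is contractible.

Conversely, suppose $\gamma$ is contractible. Choose a continuous map $\Phi:[-1,1]^2\to K$ with $\Phi(x,-1)=\gamma(m(x+1)/2)$ and with $\Phi=\gamma_0$ on the other three sides. Take $N\ge m$ so large that every barycentric coordinate of $\Phi$ changes by less than $1/3$ between points at $\ell_\infty$-distance at most $1/N$. For $z=(x,y)\in S_N$, put
$$p(z)=\left\lfloor \frac{m(x+N)}{2N}+\frac12\right\rfloor .$$
Let $h(z)$ be a vertex with largest barycentric coordinate in $\Phi(z/N)$. On the bottom side we can and do take $h(z)=\gamma_{p(z)}$. All marks are then obeyed.

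Let $z,z'$ be adjacent. Clearly $|p(z)-p(z')|\le1$. The coordinate of $h(z)$ in $\Phi(z/N)$ is at least $1/3$, so its coordinate in $\Phi(z'/N)$ is positive. Thus $h(z)$ and $h(z')$ lie in a common simplex. ∎

### 3.2 The problem $P_\gamma$

The input is a marked graph. Each vertex $v$ outputs a label and, for each mark $\sigma$, a counter $c_\sigma(v)\in\mathbb Z_3\cup\{\bot\}$. The vertex is *excused* if, for some pair of opposite marks, both counters differ from $\bot$. There are two constraints.

- **(P1)** If $c_\sigma(v)\ne\bot$ and $v$ does not carry $\sigma$, then $v$ has a neighbor $u$ with $c_\sigma(u)=c_\sigma(v)-1$.
- **(P2)** The labeling is proper on the subgraph induced by the unexcused vertices.

For any degree bound, this is an LCL of radius 1.

It is solvable on every finite marked graph. In a component containing opposite marks, use the distances to these marks modulo 3 as counters, which excuses every vertex. In any other component, set all counters to $\bot$. Use the constant label $(\gamma_0,m)$ if $\mathsf R$ occurs, and $(\gamma_0,0)$ otherwise.

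**Lemma 5.** In a solution of $P_\gamma$ on a finite forest containing no two opposite marks, no vertex is excused.

*Proof.* Suppose $c_\sigma(v)\ne\bot$. Starting at $v$, follow the neighbors supplied by (P1) as long as the current vertex does not carry $\sigma$. The walk never backtracks, because counters two steps apart differ modulo 3. In a finite forest it must therefore end, so $\sigma$ occurs. An excused vertex would thus give two opposite marks. ∎

**Lemma 6.** If $\gamma$ is contractible, then $P_\gamma$ has a deterministic $O(1)$-round algorithm that works on all marked graphs and uses no identifiers.

*Proof.* Fix a proper labeling $\varphi$ of some $S_N$. Let $\delta_\sigma(v)$ be the distance from $v$ to the nearest vertex carrying $\sigma$, truncated at $N+1$. These four numbers can be computed in $N$ rounds. Put
$$w_\sigma(v)=\max(0,N-\delta_\sigma(v)),\qquad z(v)=\bigl(w_{\mathsf R}(v)-w_{\mathsf L}(v),\ w_{\mathsf T}(v)-w_{\mathsf B}(v)\bigr)\in S_N .$$
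Vertex $v$ outputs the label $\varphi(z(v))$. Its counter $c_\sigma(v)$ is $\delta_\sigma(v)\bmod 3$ if $\delta_\sigma(v)\le N$, and $\bot$ otherwise. Shortest paths give (P1).

Let $v$ be unexcused and let $u$ be a neighbor. One of $\delta_{\mathsf L}(v),\delta_{\mathsf R}(v)$ equals $N+1$, so the corresponding weight $w_\sigma$ vanishes at both $v$ and $u$. The other weight differs by at most 1 between them. The same holds for $\mathsf B,\mathsf T$. Hence $z(u)$ and $z(v)$ are equal or adjacent, and the two labels are compatible.

If this $v$ carries $\sigma$, then $w_\sigma(v)=N$ and the opposite weight is 0. So $z(v)$ also carries $\sigma$, and the label of $v$ obeys it. This proves (P2). ∎

## 4. A square of large girth

**Lemma 7.** For all integers $k,g\ge1$ there is a simple graph $J$ of girth greater than $g$, on a nonempty set $Q$ of size $q\le 8(4k)^g$, whose edges are oriented and partitioned into classes $E_1,\dots,E_k$ so that:

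- **(a)** In each class, every vertex has indegree and outdegree at most 1.
- **(b)** If $I\subseteq\{1,\dots,k\}$ and $A,B\subseteq Q$ satisfy $|I||A||B|\ge32q^2$, then more than $2q$ edges of $\bigcup_{i\in I}E_i$ go from $A$ to $B$. The sets $A$ and $B$ may overlap.

*Proof.* Let $s=8(4k)^g$. Choose independent uniform permutations $\pi_1,\dots,\pi_k$ of an $s$-element set. Let $E_i$ consist of the edges $a\to\pi_i(a)$.

Fix $I,A,B$ with $|I||A||B|\ge8s^2$, and put $X_i=|\pi_i(A)\cap B|$. For each $A'\subseteq A$,
$$\Pr[\pi_i(A')\cap B=\emptyset]\le(1-|B|/s)^{|A'|}.$$
Averaging over all subsets $A'$ of $A$ gives
$$\mathbb E\,2^{-X_i}\le\left(1-\frac{|B|}{2s}\right)^{|A|}\le e^{-|A||B|/(2s)}.$$
By independence and Markov's inequality, $\Pr[\sum_{i\in I}X_i\le2s]\le4^se^{-4s}$. The probability that this happens for some such $I,A,B$ is at most $2^k(16/e^4)^s<1/2$.

Next, count cycles of length $\ell\le g$ in the underlying multigraph, including loops and pairs of parallel edges. There are at most $(2ks)^\ell$ candidates. Each is present with probability at most $(s-\ell)^{-\ell}\le(2/s)^\ell$. The expected total is at most $\sum_{\ell=1}^g(4k)^\ell\le s/4$. So with probability at least $1/2$ there are at most $s/2$ such cycles.

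Fix an outcome with both properties, and delete one vertex from each short cycle. The remaining number $q$ of vertices satisfies $s/2\le q\le s$. Property (b) follows because $32q^2\ge8s^2$ and $2s\ge2q$. ∎

Put $d=512|H|^2$. This constant does not depend on $\gamma$. Take $J$ from Lemma 7 with $k\ge8d$, a set $Q'\subseteq Q$ with $|Q'|\ge q/2$, and an integer $N\ge1$. We define a marked graph $G=G(J,Q',N)$.

Partition the edges of $S_N$ into eight matchings, two for each of the four directions, and orient every edge arbitrarily. Partition $\{1,\dots,8d\}$ into sets $I_1,\dots,I_8$ of size $d$.

The vertex set of $G$ is $S_N\times Q'$, and $(z,a)$ carries the marks of $z$. Join $(z,a)$ to $(z',b)$ by an edge of *color* $i$ whenever $z\to z'$ is in the $j$-th matching, $i\in I_j$, and $a\to b$ is in $E_i$.

**Lemma 8.**

- **(a)** The edge coloring of $G$ is proper, so $G$ has maximum degree at most $8d$. The girth of $G$ exceeds $g$. Opposite marks are at distance at least $2N$.
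- **(b)** Let each vertex of $G$ delete at most one incident edge. If the remaining graph has a proper labeling, then so does $S_N$.

*Proof.* (a) The coloring is proper by Lemma 7(a) and the use of matchings. A cycle in $G$ projects to a closed walk in $J$ whose consecutive edges lie in different classes. This walk does not backtrack, so its length exceeds $g$. The distance bound follows by projecting to $S_N$.

(b) Fix $z\in S_N$. Let $h_z$ be a most frequent first component of the labels in $\{z\}\times Q'$. Let $A_z$ be the set of vertices there with first component $h_z$. Then $|A_z|\ge q/(2|H|)$.

Choose a vertex of $A_z$ whose second component $p_z$ is a median of the second components in $A_z$. Define $\varphi(z)=(h_z,p_z)$. This is the label of a vertex with the marks of $z$, so it obeys those marks.

Let $A_z^+$ and $A_z^-$ consist of the vertices of $A_z$ with second component at least $p_z$ and at most $p_z$, respectively. Both sets have size at least $q/(4|H|)$. For adjacent $z,z'$ we therefore have
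$$d\,|A_z^+|\,|A_{z'}^-|\ge32q^2 .$$
By Lemma 7(b), more than $2q$ edges of $G$ join these two sets. The sets contain at most $2q$ vertices in total, so one of these edges survives the deletions. Its ends have compatible labels, which gives $h_z\sim h_{z'}$ and $p_z\le p_{z'}+1$. Exchanging $z$ and $z'$ shows that $\varphi(z)$ and $\varphi(z')$ are compatible. ∎

Against a $t$-round algorithm we will always take
$$\rho=t+3,\qquad N=\rho+1,\qquad g=2\rho+1. \tag{1}$$
By Lemma 8(a), every ball of radius $\rho$ in $G$ then induces a tree containing no two opposite marks.

## 5. Proof of Theorem 1

Put $D=8d+1$.

**Proposition 9.** There is an $\varepsilon>0$ such that the following holds for all large $n$. Suppose a deterministic, randomized or quantum algorithm solves $P_\gamma$ on marked $n$-node trees of maximum degree $D$ in $t\le\varepsilon\log n$ rounds. Then $S_{t+4}$ has a proper labeling, and so $\gamma$ is contractible.

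*Proof.* Use the parameters (1), with $k=8d$ and $Q'=Q$. Form $G^+$ by attaching a private path of $\rho$ unmarked vertices to each vertex of $G$. It has maximum degree at most $D$, and its number of vertices is at most
$$(\rho+1)(2N+1)^2\cdot 8(32d)^g=2^{O(t+1)}.$$
For small $\varepsilon$ and large $n$, this is less than $n$. Give $G^+$ ports and distinct identifiers from $\{1,\dots,n\}$, and run the algorithm on it with parameter $n$.

Fix $v\in G$. Its radius-$\rho$ ball in $G^+$ is a tree containing no two opposite marks. Lengthen the private path of $v$, using unused identifiers, to turn this ball into an $n$-node tree $Y_v$.

By Lemma 5, no vertex is excused in any solution on $Y_v$. So on $Y_v$, with probability at least $1-1/n$, the label of $v$ obeys its marks and is compatible with the labels of all its neighbors.

The set consisting of $v$ and its neighbors has the same radius-$t$ neighborhood in $Y_v$ and in $G^+$. The same probability bound therefore holds on $G^+$. Since $G$ has fewer than $n$ vertices, a union bound shows that some execution labels $G$ properly. Apply Lemma 8(b) and Lemma 4. ∎

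It remains to remove the inputs and reduce the degree. We encode both in the shape of the tree, as is done for other problems in [3, 9].

**Encoding.** Number the sets of marks $1,\dots,16$, and put $\ell=D+33$. Let $F$ be a marked tree of maximum degree $D$. Replace each vertex, with mark set number $j$, by a gadget consisting of:

- a path $x_0,\dots,x_D$;
- two pendant paths at $x_0$, of lengths $j$ and $33-j$;
- a pendant path of length $\ell$ at each $x_i$ with $i\ge1$, called the $i$-th *arm*.

For an edge of $F$ with port numbers $i$ and $i'$, join the tips of the corresponding $i$-th and $i'$-th arms by an edge. The result $\operatorname{enc}(F)$ is a tree of maximum degree 3. All gadgets have the same number $\kappa$ of vertices.

**Decoding.** Let $Y$ be any tree of maximum degree 3. A *leg* at a vertex is a path from it to a leaf whose inner vertices have degree 2. A *site of type* $j\in\{1,\dots,16\}$ is a degree-3 vertex that has exactly two legs of length at most 32, with lengths $j$ and $33-j$.

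The marked graph $\operatorname{dec}(Y)$ has the sites as vertices, with marks given by their types. Two sites are adjacent if their distance in $Y$ is at most $4\ell$.

The sites of $\operatorname{enc}(F)$ are exactly the vertices $x_0$. Sites of adjacent vertices of $F$ are at distance at most $2D+2\ell+1\le4\ell$. All other pairs of sites are at distance at least $4\ell+2$. Hence $\operatorname{dec}(\operatorname{enc}(F))=F$.

**The LCL.** Every vertex of $Y$ outputs a symbol from the output alphabet of $P_\gamma$. The outputs at the sites must solve $P_\gamma$ on $\operatorname{dec}(Y)$. This condition has constant radius, uses no inputs, and is computable from $\gamma$.

Suppose $\gamma$ is contractible. The nodes decode $Y$ and simulate the algorithm of Lemma 6 with constant overhead. That lemma holds on all graphs, so cycles in $\operatorname{dec}(Y)$ cause no difficulty.

Conversely, a $t(n)$-round algorithm for the new LCL gives a $t(\kappa n)$-round algorithm for $P_\gamma$ on $n$-node trees. The vertex with identifier $a$ simulates its gadget, using the identifiers $\kappa(a-1)+1,\dots,\kappa a$. If $\gamma$ is not contractible, Proposition 9 gives the $\Omega(\log n)$ lower bound. This proves Theorem 1. ∎

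## 6. Proof of Theorem 2

The interior of a regular tree has no shape in which to encode marks. Instead, we make the algorithm orient the edges, and we read the marks from its orientation. We then choose identifiers that force the algorithm to produce the graph of Section 4, apart from a few missing edges.

### 6.1 The problem

Put $\nu=16((8d)^2+1)$ and $\Delta_0=2\nu$, and fix $\Delta\ge\Delta_0$. Identify $\{0,\dots,\nu-1\}$ with the pairs consisting of a set of marks and one of $(8d)^2+1$ *tags*.

A solution of $P_\gamma^\Delta$ consists of an orientation of the edges and a $P_\gamma$-output at every node. The orientation determines the following data.

- The *vote* of $v$ is $\operatorname{vote}(v)=\lfloor\operatorname{indeg}(v)/2\rfloor$.
- If more than $\Delta/2$ neighbors of $v$ have the same vote $i<\nu$, then $\operatorname{name}(v)=i$, and $v$ carries the marks encoded by $i$. Otherwise $\operatorname{name}(v)=\bot$, and $v$ carries no marks.
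- An edge $uv$ is *live* if $\operatorname{vote}(u)\ne\operatorname{name}(v)$ and $\operatorname{vote}(v)\ne\operatorname{name}(u)$.

The outputs must solve $P_\gamma$ on the marked graph formed by the live edges.

To write this as a node-edge problem, let the *record* of a node consist of its vote, name and $P_\gamma$-output. The half-edge of $uv$ at $v$ carries a direction (in or out), the record of $v$, and the record of $u$.

The edge constraint requires opposite directions and matching copies of both records. The node constraint requires that $v$ gives the same record for itself on all its half-edges, that its vote and name are correct, and that (P1) and (P2) hold at $v$. All of this can be read from the multiset of labels around $v$.

The problem is solvable on every tree, because $P_\gamma$ is. If $\gamma$ is contractible, orient each edge toward its larger identifier, compute votes and names, and run the algorithm of Lemma 6 on the live edges. This takes $O(1)$ rounds.

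For the converse, let $\mathcal A$ be a deterministic algorithm that solves $P_\gamma^\Delta$ on $n$-node $\Delta$-regular trees in $t$ rounds, where $1\le t\le\varepsilon\log n$. Here $\varepsilon>0$ is small in terms of $\Delta$, and $n$ is a large size for which such trees exist. We show that $\gamma$ is contractible.

### 6.2 Identifiers

Use the parameters (1), and take $J$ from Lemma 7 with $k=512\Delta^3$. For small $\varepsilon$ and large $n$ we have $q\le n$, so we regard $Q$ as a set of identifiers.

For $\alpha\in\{1,\dots,\Delta\}$, let $J_\alpha$ be the undirected graph formed by the $512\Delta^2$ classes $E_i$ with $i\equiv\alpha\pmod\Delta$. Lemma 7(b) gives:

> **(E)** Any two subsets of $Q$ of size at least $q/(4\Delta)$, possibly equal, are joined by an edge of $J_\alpha$.

Consider a graph with a proper edge coloring by $1,\dots,\Delta$. We use the colors as port numbers. An *assignment* is a partial map from its vertices to $Q$ that sends each edge of color $\alpha$ with both ends assigned to an edge of $J_\alpha$.

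An assignment sends paths to nonbacktracking walks in $J$. Hence the identifiers along an assigned path of length at most $g$ are distinct. This gives:

> **(V)** Let $uu'$ be an edge of a properly edge-colored $\Delta$-regular graph, finite or infinite, of girth greater than $g$. Suppose an assignment covers all vertices within distance $t$ of $\{u,u'\}$. Then the outputs of $\mathcal A$ at $u$ and $u'$ satisfy both node constraints and the edge constraint on $uu'$.

Indeed, the vertices within distance $t$ of $\{u,u'\}$ have distinct identifiers. The vertices within distance $t+1$ form a $\Delta$-regular tree with at most $n$ nodes. By expanding leaves, and using fresh identifiers beyond distance $t$, we obtain an $n$-node instance in which $u$ and $u'$ have the same views as before.

### 6.3 Forcing the direction of an edge

For $a\in Q$, a color $\alpha$ and a direction $o\in\{\text{in},\text{out}\}$, we define a game $\Gamma(a,\alpha,o)$ between two players, Outer and Inner.

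The board is the infinite properly edge-colored $\Delta$-regular tree. Its root $u$ has identifier $a$. The *branch* is the part of the tree reached from $u$ through the edge of color $\alpha$. For $j=1,\dots,t$:

1. Outer extends the assignment to the vertices of the branch at distance $j$ from $u$.
2. Inner extends it to all other vertices at distance $j$ from $u$.

A player with no legal move loses. If the play is completed, the view of $u$ is determined. Outer then wins if and only if $\mathcal A$ outputs direction $o$ on the half-edge of color $\alpha$ at $u$.

This is a finite game of perfect information, so one player has a winning strategy. Call $a$ *good* if Outer has a winning strategy in $\Gamma(a,\alpha,o)$ for all $\alpha$ and $o$. Let $Q'$ be the set of identifiers that have a good $J_\alpha$-neighbor for every $\alpha$.

**Lemma 10.** $|Q'|\ge q/2$.

*Proof.* Fix $\alpha$ and $o$. We claim that the identifiers $a$ for which Inner wins $\Gamma(a,\alpha,o)$ form an independent set of $J_\alpha$.

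Suppose that $a$ and $b$ are two such identifiers and are adjacent in $J_\alpha$. Assign them to the ends $u,u'$ of an edge of color $\alpha$. Play the two games rooted at $u$ and at $u'$ simultaneously. The identifiers $b$ and $a$ serve as Outer's first moves.

In step $j$, Inner's winning strategy for $u$ assigns the vertices at distance $j$ from $u$ on the side of $u$. Inner's winning strategy for $u'$ does the same on the side of $u'$. For $j<t$, each of these moves serves as Outer's move $j+1$ in the other game.

All moves are legal, and Inner wins both plays. So $u$ and $u'$ both output the direction opposite to $o$ on their common edge. This violates the edge constraint and contradicts (V), proving the claim.

By (E), each of these $2\Delta$ independent sets has fewer than $q/(4\Delta)$ elements. Hence more than $q/2$ identifiers are good. By (E) again, for each $\alpha$, fewer than $q/(4\Delta)$ identifiers lack a good $J_\alpha$-neighbor. Thus $|Q\setminus Q'|<q/4$. ∎

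Fix a winning strategy for Outer in every game $\Gamma(a,\alpha,o)$ with $a$ good.

### 6.4 Forcing the square

Let $G=G(J,Q',N)$. Give $(z,a)$ the identifier $a$. This is an assignment, because $E_i\subseteq J_i$ for $i\le8d$.

Choose tags greedily so that distinct vertices within distance 2 in $G$ have different tags. Let $\mu(v)<\nu$ encode the marks and tag of $v$. Then the neighbors of any vertex have pairwise different values of $\mu$.

For an induced subgraph $F$ of $G$, we build a properly edge-colored $\Delta$-regular graph $X(F)$ with an assignment.

1. For each $v\in F$ and each color $\alpha$ missing at $v$ in $F$, attach a new *buffer* vertex to $v$ by an edge of color $\alpha$. Give it the least good $J_\alpha$-neighbor of the identifier of $v$.
2. At each buffer, attach an infinite branch for each of its other $\Delta-1$ colors. If the buffer is attached to $v$, give the first $2\mu(v)$ branches, in order of color, the *target* direction "in". Give the others the target "out". This is possible because $2\mu(v)\le\Delta-1$.
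3. Assign identifiers in the branches in stages $j=1,\dots,t$. In stage $j$, each branch assigns its vertices at distance $j$ from its buffer. It uses Outer's fixed strategy for the buffer's identifier, the branch's color and the branch's target. The identifiers outside that branch serve as Inner's moves.

Step 3 is well defined. The graph $X(F)$ has girth greater than $g$, so the radius-$t$ ball around a buffer can be identified with that part of the game board. Outer's move $j$ requires only the identifiers within distance $j-1$ of the buffer. These belong to $F$, to buffers, or to branch vertices of depth at most $j-1$, so they are already legally assigned. Since the strategy is winning, it supplies a legal move.

After stage $t$, every play is complete and is won by Outer. Property (V) applies to every edge with an end in $F$. We evaluate $\mathcal A$ at the vertices of $F$ and at the buffers. Let $F_{\rm live}$ be the spanning subgraph of $F$ formed by its live edges.

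**Lemma 11.** The outputs solve $P_\gamma$ on $F_{\rm live}$, with the marks inherited from $G$. Moreover, $F_{\rm live}$ is obtained from $F$ by letting each vertex delete at most one incident edge.

*Proof.* Every branch achieves its target. So a buffer attached to $v$ has indegree $2\mu(v)$ or $2\mu(v)+1$, and its vote is $\mu(v)$.

The vertex $v$ has at least $\Delta-8d>\Delta/2$ buffers. Therefore $\operatorname{name}(v)=\mu(v)$. In particular, $v$ has the intended marks, and none of its edges to buffers is live. The first assertion now follows from (V).

An edge $vw$ of $F$ fails to be live only if $\operatorname{vote}(w)=\mu(v)$ or $\operatorname{vote}(v)=\mu(w)$. Charge it to $w$ in the first case, and to $v$ otherwise. Each vertex has one vote, and its neighbors in $F$ have different values of $\mu$. So each vertex is charged at most once. ∎

**Lemma 12.** In $X(G)$, no vertex of $G$ is excused.

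*Proof.* Fix $v\in G$, and let $F$ be the subgraph induced by its radius-$\rho$ ball. This is a finite tree containing no two opposite marks. By Lemmas 11 and 5, $v$ is not excused in $X(F)$. It suffices to show that $v$ has the same view in $X(F)$ and in $X(G)$.

Since $\rho>t$, the radius-$t$ balls around $v$ in the two graphs have the same vertices of $G$, buffers, colors and targets. The identifiers of these vertices of $G$ and of these buffers also agree.

For branch vertices we use induction on the distance from $v$. Let $w$ lie at depth $j$ in a branch at a buffer $u$, with
$$\operatorname{dist}(v,w)=\operatorname{dist}(v,u)+j\le t.$$
In both graphs, the identifier of $w$ is computed by the same strategy from the identifiers within distance $j-1$ of $u$. Those vertices are strictly closer to $v$ than $w$ is, so their identifiers agree by induction. Hence the identifier of $w$ agrees too. ∎

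By Lemmas 11 and 12, the outputs give a proper labeling of $G_{\rm live}$. Lemma 8(b) then gives a proper labeling of $S_N$, so $\gamma$ is contractible by Lemma 4. This proves Theorem 2. ∎

## 7. Proof of Corollary 3

**(a)** In each of the three models, the LCL of Theorem 1 is solvable in $O(f(n))$ rounds if and only if $M$ halts.

**(b)** Ask for a solution of that LCL together with a proper 4-coloring, which has complexity $\Theta(\log^* n)$ on trees of maximum degree 3 [16]. The combined problem has complexity $\Theta(\log^* n)$ if $M$ halts, and $\Omega(\log n)$ otherwise. For the second statement, replace the coloring by sinkless orientation, which has randomized complexity $\Theta(\log\log n)$ [20, 21].

**(c)** Suppose such a bound were computable, and let $t$ be its value on the LCL built from $\gamma$ in Section 5. If $\gamma$ is contractible, the simulation in Section 5 and Proposition 9 give a proper labeling of $S_{t+4}$. If $\gamma$ is not contractible, Lemma 4 rules one out. Exhaustive search would therefore decide contractibility.

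**(d)** We use two standard facts about round elimination [11, 12, 22]. First, it is a finite check whether a given problem is a nontrivial fixed point and a relaxation of another given problem. Second, a problem with such a relaxation needs $\Omega(\log n)$ deterministic rounds.

Consider the machines $M$ whose problem in Theorem 2 has such a relaxation. By the first fact, they form a recursively enumerable set. By the second fact and Theorem 2, none of them halts. The set of all nonhalting machines is not recursively enumerable, so some nonhalting machine lies outside this set. Its problem is solvable, needs $\Omega(\log n)$ rounds, and has no such relaxation. ∎

The proof of (d) applies to any sound, recursively enumerable system of lower-bound certificates.

**What remains open.** The constant $\Delta_0$ is large, and Theorem 2 does not cover 3-regular trees. Its logarithmic lower bound is deterministic, so the boundary between randomized $O(\log\log n)$ and $\Omega(\log n)$ remains open in the special case of regular trees without inputs.
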